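# Phase coexistence for Ising spins with Kac interaction and random field in dimension $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study ferromagnetic Ising spins on $\mathbb Z^d$, $d\ge3$, with a Kac interaction of finite range $\gamma^{-1}$ and an i.i.d. external field of arbitrary law and strength. We prove that every non-degenerate point of phase coexistence of the mean field theory survives for small $\gamma>0$, up to a shift of the parameters that vanishes with $\gamma$. The phases need not be related by a symmetry. In particular, the model with a bimodal field has a first order transition, with three coexisting phases, in three dimensions.

*Key words:* random field Ising model; Kac interaction; first order transition; multiscale analysis.

*Mathematics Subject Classification:* 82B44, 82B26, 60K35.

## 1. Introduction

We consider Ising spins in a quenched random field, coupled by a Kac potential of range $\gamma^{-1}$. As $\gamma\to0$, the free energy of a Kac model converges to that of mean field theory [LP]. This does not decide whether there is a phase transition at a fixed $\gamma>0$. Without disorder, such transitions were established in $d\ge2$: see [CP], [BZ] for symmetric phases and [LMP] for phases with no symmetry.

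A random field changes the answer. It destroys coexistence in $d\le2$ [AW]; the one dimensional Kac model is described in [COP]. For the nearest neighbor model in $d\ge3$, order survives a weak symmetric field [I], [BK]. A short proof was found in [DZ], and [DLX] extended the result to all subcritical temperatures. The argument of [DZ] flips the field inside a contour, and its generalization [CZLZ] still assumes a local symmetry between the phases. For the Kac model in $d\ge3$, the closest work is that of Bovier and Külske [Ku], [BKu]. They outline a proof of ferromagnetic order at low temperature and small randomness.

Mean field theory predicts much more. Order should persist for fields of order one. Moreover, for a field $\pm\theta$ the transition should be of first order at low temperature, with a paramagnetic phase coexisting with two ferromagnetic ones [A], [SW]. Whether such a transition can occur in three dimensions has long been debated. For the nearest neighbor model, the simulations in [FME] attribute its apparent signs to finite size effects.

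Our main result confirms the mean field predictions on coexistence for the Kac model, in every $d\ge3$ and for any number of phases. To our knowledge this is new both for strong fields and for phases not related by a symmetry.

The starting point is an idea of Benois, Mourragui, Orlandi, Saada and Triolo [BMOST], who used it for the Glauber dynamics of this model. One colors the sites by the value of the field. The colored magnetizations then form a mean field system, and a contraction gives the cost of the total magnetization. We do this in small blocks. A field of any strength is thereby absorbed into a deterministic functional, and only the small fluctuations of the color densities remain random.

It remains to compare the free energies of two unrelated phases inside a contour. We write each as a sum of nearly local increments and apply the Imry–Ma argument, in a form inspired by [FFS]. Locality requires decay of correlations, which in turn requires control of contours. We therefore prove the two together, by an induction on scales in the spirit of [BK]. We also borrow the truncation of free energies from [Z], the finite size approach to mixing from [MO], and the resampling procedure of [MT].

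Section 2 contains the model and the results. Section 3 treats the colored block system and Section 4 the contours. Section 5 states two lemmas on the disorder, and Section 6 deals with correlations. The induction is carried out in Section 7, and the results are deduced in Section 8. Two appendices (Sections 9 and 10) contain the remaining proofs.

## 2. The model and the main results

**The Kac potential:** Let $J:\mathbb R^d\to[0,\infty)$ be even, Lipschitz, not identically zero and supported in $[-1,1]^d$. Set
$$J_\gamma(x)=\frac{J(\gamma x)}{\sum_{y\in\mathbb Z^d}J(\gamma y)},\qquad (J_\gamma*s)_x=\sum_yJ_\gamma(x-y)s_y .$$

**The disorder:** The real variables $\omega_x$, $x\in\mathbb Z^d$, are i.i.d., with probability $\mathbb P$ and expectation $\mathbb E$. The inverse temperature $\beta=\beta(\lambda)>0$ and the fields $g_x=g(\lambda,\omega_x)\in\mathbb R$ depend on a parameter $\lambda\in\mathbb R^n$ near $0$. We assume that $\beta$ and $\tanh g$ are $C^2$ in $\lambda$, with derivatives bounded uniformly in $\omega_x$. The main example is
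$$g_x=\beta(h+\theta\omega_x),\qquad\theta>0,\tag{2.1}$$
where $\lambda$ displaces some of $\beta,h,\theta$, and the law of $\omega_x$ is arbitrary.

**The Gibbs measures:** These are the DLR measures on $\{-1,1\}^{\mathbb Z^d}$ for the formal weight
$$\exp\Big\{\frac\beta2\sum_{x,y}J_\gamma(x-y)\sigma_x\sigma_y+\sum_xg_x\sigma_x\Big\}.$$
A *covariant state* is a measurable choice $\omega\mapsto\mu_\omega$ of Gibbs measures which commutes with translations almost surely.

**The mean field free energy:** Let
$$\kappa_x(t)=\log\frac{\cosh(t+g_x)}{\cosh g_x},\qquad\kappa=\mathbb E\kappa_0,\qquad\varphi_\lambda(m)=\frac\beta2m^2-\kappa(\beta m),\quad|m|\le1 .$$
Its minimizers solve $m=\kappa'(\beta m)=\mathbb E\tanh(\beta m+g_0)$. We make two assumptions.

**(H1)** The function $\varphi_0$ has finitely many global minimizers $m_1,\dots,m_r$, and $\varphi_0''(m_q)>0$ for every $q$.

**(H2)** Either $m_{q_0},\dots,m_{q_n}$ are all the minimizers, or the law of $g_0$ is symmetric for every $\lambda$ and they are the non-negative ones. The map $\lambda\mapsto\big(\varphi_\lambda(m_{q_i})-\varphi_\lambda(m_{q_0})\big)_{1\le i\le n}$ has an invertible derivative at $0$. The case $n=0$ is allowed.

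**Theorem 2.1.** *Let $d\ge3$ and assume (H1), (H2). For all small $\gamma$ there is $\lambda_\gamma$, with $|\lambda_\gamma|\le\gamma^{1/8}$, at which the model has covariant states $\mu^1,\dots,\mu^r$ such that*
$$\lim_{\gamma\to0}\mathbb E\,\mu^q_\omega\big(|(J_\gamma*\sigma)_0-m_q|\big)=0,\qquad q=1,\dots,r.\tag{2.2}$$
*For small $\gamma$, the measures $\mu_\omega^1,\dots,\mu_\omega^r$ are almost surely distinct.*

The next two statements concern (2.1), with $d\ge3$ and $\gamma$ small.

**Corollary 2.2.** *Suppose that (H1) holds with $r=2$ at $(\beta,h_0,\theta)$. Then two phases coexist at $(\beta,h_\gamma,\theta)$ for some $h_\gamma\to h_0$. If $\omega_0$ is symmetric and $h_0=0$, one can take $h_\gamma=0$. For standard Gaussian $\omega_0$ and $h=0$, this applies throughout the mean field ordered region $\beta\,\mathbb E\cosh^{-2}(\beta\theta\omega_0)>1$.*

**Corollary 2.3.** *Let $\omega_0=\pm1$ with equal probabilities, $h=0$ and $\beta>3/2$. There are $m^*>0$ and $\theta_\gamma\to\theta_c(\beta)>0$ such that at $\theta_\gamma$ three covariant states coexist, with magnetizations tending to $-m^*$, $0$ and $m^*$. The quenched pressure is not differentiable in $\theta$ at $\theta_\gamma$.*

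**Remark 2.4.** Corollary 2.3 covers the whole mean field first order line, which ends at the tricritical value $\beta=3/2$. The restriction $d\ge3$ in Theorem 2.1 is necessary by [AW]. We make no claim on uniqueness away from $\lambda_\gamma$, or on the nearest neighbor model.

## 3. The colored block system

Throughout, $|\lambda|\le\gamma^{1/8}$ and $\gamma$ is small. We fix a small $\zeta>0$, less than one eighth of the distance between any two minimizers. Constants $c,C$ never depend on $\gamma$, $\lambda$, the disorder, or the scale index $k$ used later. We write $\varphi_*=\min\varphi_0$.

**Blocks and cells:** Partition $\mathbb Z^d$ into cubic *blocks* of side $\ell=\lfloor\gamma^{-1/2}\rfloor$. Group them into cubic *cells*, whose side is the least multiple of $\ell$ exceeding $2\gamma^{-1}+2$. A cell contains $N\asymp\gamma^{-d}$ sites.

We identify cells with points $z\in\mathbb Z^d$ and use the sup distance. Cells at distance one are *adjacent*, and connectedness refers to this relation. Only equal or adjacent cells interact. The box of cells with center $z$ and radius $R$ is $Q(z,R)$. For a set $V$ of cells, $|V|$ is its cardinality and $\partial V$ is the set of its cells adjacent to $V^c$. We also regard $V$ as a set of sites, and write $\#A$ for the number of sites in $A$.

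A finite set of cells is *solid* if its complement is connected. A finite set $A$ of sites is *admissible* if:

- at most two blocks meet both $A$ and $A^c$;
- each cell not contained in $A$ is equal or adjacent to a cell in the infinite component of the cells disjoint from $A$.

Solid sets are admissible.

**Free energies:** Let $\langle\cdot\rangle$ be the expectation for independent spins with means $\tanh g_x$. Given an admissible $A$, a finite set $U$ of cells and $s\in[-1,1]^{\mathbb Z^d}$, put
$$H_U(s)=\frac\beta2\sum_{x\in A\cap U}s_x^2-\frac\beta4\sum_{(x,y):\ x\in U\text{ or }y\in U}J_\gamma(x-y)(s_x-s_y)^2 .$$
A *$q$-state in a box $Q$, with domain $A$,* is the Gibbs measure in $A\cap Q$ with boundary condition $m_q$ off $A$ and prescribed spins on $A\setminus Q$. Its density with respect to $\langle\cdot\rangle$ is proportional to $e^{H_Q(s)}$, where $s$ is $\sigma$ extended by the boundary condition. When $Q\supset A$ we call it $\mu_A^q$ and set $F^q(A)=\log\langle e^{H_Q(s)}\rangle$. With $v=s-m_q$,
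$$F^q(A)=\log\Big\langle\exp\Big\{\beta\sum_{x\in A}\big(m_q\sigma_x-\tfrac12m_q^2\big)+\frac\beta2\sum_{x,y\in A}J_\gamma(x-y)v_xv_y\Big\}\Big\rangle .\tag{3.1}$$
Adding one site, or changing the field at one site, changes $F^q$ by at most $C$.

**The colors:** Suppose first that the field takes finitely many values, and color each site accordingly. Within a block $b$, the spins of each color are i.i.d. under $\langle\cdot\rangle$. The colored magnetizations thus have a rate function determined by the color densities. Its contraction to the total magnetization is the Legendre transform of
$$\kappa_b=\ell^{-d}\sum_{x\in b}\kappa_x .$$
For any law of the field, Chernoff's inequality gives the consequence we need:
$$\big\langle\mathbf 1\{\ell^{-d}\textstyle\sum_{x\in b}\sigma_x=u\}\big\rangle\le\exp\{-\ell^d(\beta u^2-\kappa_b(\beta u))\}.\tag{3.2}$$

Call a cell *regular* if, in each of its blocks, $\kappa_b-\kappa$ and its first two derivatives are at most $\gamma^{1/4}$ in absolute value on $[-\beta,\beta]$. By Hoeffding's inequality on a grid of values of $t$, a cell is irregular with probability at most $e^{-c/\gamma}$. Let $\operatorname{irr}(U)$ be the number of irregular cells in $U$, and
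$$\operatorname{err}(U)=N\big(\gamma^{1/4}|U|+\operatorname{irr}(U)\big).$$
We denote by $u$ the function obtained by averaging $s$ over each block.

**Lemma 3.1.** *Let $s=\sigma$ on $A\cap U$ and $s=m_q$ on $U\setminus A$.*

*(a) Suppose that $s$ is fixed and constant on each block outside $U$. For any function $\Psi(u)\in[-\infty,\infty)$,*
$$\log\langle e^{H_U(s)+\Psi(u)}\rangle\le\sup_u\{\Psi(u)-\Phi_U(u)\}+C\operatorname{err}(U),$$
*where*
$$\Phi_U(u)=\sum_{x\in A\cap U}\varphi_\lambda(u_x)+\frac\beta4\sum_{x\in U}\big(u_x-(J_\gamma*u)_x\big)^2 .$$

*(b) Suppose that $s=m_q$ outside $U$. If $\|w\|_\infty\le2$, then*
$$\log\big\langle e^{H_U(s)+\beta\sum_{x\in U}(s_x-m_q)(J_\g*w)_x}\big\rangle\ge-\varphi_\lambda(m_q)\#(A\cap U)-C\operatorname{err}(U)-C\gamma^{1/8}N|U|\,\|w\|_\infty .$$

**Proof.** The convolution of $J_\gamma$ with a bounded function is $C\gamma$-Lipschitz. Hence replacing a bounded function by its block averages, in any of the bilinear terms, costs $O(\gamma^{1/2}N|U|)$. Each block cut by $A$ costs a further $O(\ell^d)$.

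(a) After expanding the squares, this gives $H_U(s)=H_U(u)+O(\operatorname{err}(U))$. Jensen's inequality gives
$$\sum_yJ_\gamma(x-y)(u_x-u_y)^2\ge(u_x-(J_\gamma*u)_x)^2 .$$
Now apply (3.2) in each block, and sum over the at most $\ell^d+1$ values of each block average.

(b) Use the form (3.1). Tilting each spin by $e^{\beta m_q\sigma_x}$ extracts the factor $\exp\{-\varphi_\lambda(m_q)\#(A\cap U)+O(\operatorname{err}(U))\}$. Under the tilted product measure, the mean of $v$ averaged over a block of a regular cell is $\kappa_b'(\beta m_q)-m_q=O(\gamma^{1/8})$. Apply Jensen's inequality to the two remaining terms. ∎

In particular, if $V$ is solid and consists of regular cells, then
$$|F^q(V)+\varphi_*N|V||\le C\gamma^{1/8}N|V|.\tag{3.3}$$
By (H1), $\varphi_0(u)-\varphi_*\ge c\min_q(u-m_q)^2$. Therefore, for $u,w\in[-1,1]$,
$$\varphi_0(u)-\varphi_*+\frac\beta4(u-w)^2\ \ge\ \begin{cases}c\min_q(w-m_q)^2&\text{always},\\ c(u-m_q)^2&\text{if }|w-m_q|\le2\zeta.\end{cases}\tag{3.4}$$

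## 4. Contours

Group the cells into cubic *tiles* of side $K$, an even constant chosen below. A cell or tile is *$q$-good* if $|(J_\gamma*s)_x-m_q|\le\zeta$ at all its sites. It is *bad* if it is not $q$-good for any $q$.

Since $J_\gamma*s$ is Lipschitz, adjacent good cells have the same label, and a bad tile contains a site where $J_\gamma*s$ is farther than $\zeta$ from every minimizer. In a $q$-state, a cell disjoint from the domain is never $q'$-good for $q'\ne q$, because $J_\gamma*s=m_q$ at its center.

A *contour* $\Gamma$ is a finite connected component of the bad tiles. Let $\Gamma^+$ be the set of cells within distance $K$ of $\Gamma$. The contour has *type $q$* if the tile following its lexicographically last tile in the first coordinate direction is $q$-good.

We use the following fact [T]: if a set and its complement are both connected, and one of them is finite, then the inner boundary of each is connected.

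A *droplet* is a component of the tiles that are not $q$-good. Fill the holes of a finite droplet. The inner boundary of the resulting set is connected, and its tiles are bad, since each touches a $q$-good tile. Hence **every finite droplet contains a contour of type $q$ with the same bounding box.**

For a finite connected set $\Gamma$ of cells, define
$$D(\Gamma,A)=N\operatorname{irr}(\Gamma)+\max\sum_i|F^{q_i}(V_i)-F^q(V_i)|.$$
The maximum is over all labels and all families of disjoint solid sets $V_i\subset A$ with $\partial V_i\subset\Gamma$. We say that $\Gamma$ is *stable within $A$* if $D(\Gamma,A)\le\tau N|\Gamma|$, and *stable* if this holds for $A=\mathbb Z^d$. Stability depends only on the disorder in the bounding box of $\Gamma$.

**Proposition 4.1.** *There are constants $K,\tau,c>0$ with the following property. If $\mu$ is a $q$-state in $Q$ with domain $A$, and $\Gamma^+\subset Q$ is stable within $A$, then*
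$$\mu(\Gamma\text{ is a contour of type }q)\le e^{-cN|\Gamma^+|}.$$

**Proof.** Let $\Gamma$ consist of $t$ tiles, and let $U_j$ be the set of cells within distance $j$ of $\Gamma$. The layers $U_j\setminus U_{j-1}$, $1\le j\le K$, consist of good cells. Writing $q(x)$ for the label at $x$, put
$$e_j=\sum_{x\in U_j\setminus U_{j-1}}(u_x-m_{q(x)})^2,\qquad E_j=Nt+\sum_{1\le i<j}e_i .$$

*Cutting along a layer.* Fix $1\le j<K$ and let $U=U_j$. Let $V_0,V_1,\dots$ be the components of $U^c$, with $V_0$ infinite. Each $\partial V_i$ is connected, so it carries a single label $q_i$, shared by the adjacent cells of $U$. We have $q_0=q$, and the finite components are solid.

If $q_i\ne q$, then $V_i\subset A$. Otherwise admissibility would give an infinite path of cells disjoint from $A$ starting in or next to $V_i$. This path would contain a $q_i$-good cell, which is impossible.

Let $s^U$ equal $s$ on $U$ and $m_{q_i}$ on each $V_i$. Let $s^i$ equal $s$ on $V_i$ and $m_{q_i}$ elsewhere. Expanding squares gives
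$$H_Q(s)=H_U(s^U)+\sum_{i\ge0}H_{V_i\cap Q}(s^i)+X,\tag{4.1}$$
where
$$X=\beta\sum_i\sum_{x\in U,\,y\in V_i}J_\gamma(x-y)(s_x-m_{q_i})(s_y-m_{q_i}).$$
Passing to block averages,
$$X\le C_1(e_j+e_{j+1})+C\gamma^{1/2}N|U|.$$

Let $u^U$ be the block average of $s^U$. On $U_{j-1}$ we have $J_\gamma*u^U=J_\gamma*u=J_\gamma*s+O(\gamma^{1/2})$. Each bad tile contains at least $cN$ sites where this function is at distance at least $\zeta/2$ from the minimizers. So (3.4) gives
$$\Phi_U(u^U)\ge\varphi_*\#(A\cap U)+c_1E_j-C\gamma^{1/8}N|U|.$$
The constants $c_1,C_1$ do not depend on $K$.

*Choice of the layer.* Some odd $j<K$ satisfies $C_1(e_j+e_{j+1})\le c_1E_j/2$. Otherwise
$$(1+c_1/2C_1)^{K/2}Nt\le E_{K+1}\le5(3K)^dNt,$$
which is false if $K$ is fixed large enough.

*Comparison of weights.* Fix such a $j$ and the labels; there are at most $Kr^{|\Gamma^+|}$ choices. Let $Z_0=\langle e^{H_{V_0\cap Q}(s^0)}\rangle$. Sum first over the spins in $U$, using Lemma 3.1(a), and then over the others. The weight of the corresponding configurations is at most
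$$Z_0\exp\Big\{\sum_{i\ge1}F^{q_i}(V_i\cap A)-\varphi_*\#(A\cap U)-\frac{c_1}2Nt+C\mathcal R\Big\},$$
where $\mathcal R=N(\gamma^{1/8}|U|+\operatorname{irr}(U))$.

For the full partition function, use (4.1) with all labels equal to $q$. Lemma 3.1(b), with $w=(s-m_q)\mathbf 1_{U^c}$, gives the lower bound
$$Z_0\exp\Big\{\sum_{i\ge1}F^q(V_i\cap A)-\varphi_*\#(A\cap U)-C\mathcal R\Big\}.$$
The ratio is at most $\exp\{-c_1Nt/2+C\gamma^{1/8}N|\Gamma^+|+CD(\Gamma^+,A)\}$. Since $|\Gamma^+|\le(3K)^dt$, a small $\tau$ gives the result. ∎

At most $C^j$ connected sets of $j$ cells contain a given cell. Hence, for a box $Q'\subset Q$,
$$\mu\big(\exists\text{ a contour of type }q:\ \Gamma^+\subset Q',\ |\Gamma^+|\ge\rho,\ \Gamma^+\text{ stable within }A\big)\le|Q'|e^{-cN(\rho\vee1)}.\tag{4.2}$$

## 5. Two lemmas on the disorder

Both lemmas are proved in Appendix A. The first is where $d\ge3$ is needed.

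**Lemma 5.1.** *There are integers $M_0,C_0$ and $\epsilon_0\in(0,1/2)$, depending only on $d$, with the following property. Let $C_*$ be fixed and $L$ large. Let $\xi$ be a stationary field on the cells such that $|\xi|\le C_*$, $\mathbb E|\xi(z)|\le L^{-M_0}$, and $\xi(z)$ depends only on the disorder in $Q(z,2L)$. Then there is a random field $Y[\xi]$, with values in $[0,\infty]$, such that:*

*(a) for every realization and every finite set $V$ of cells,*
$$\Big|\sum_{z\in V}(\xi(z)-\mathbb E\xi)\Big|+\sum_{z\in V:\ Q(z,2L)\not\subset V}|\xi(z)|\le\sum_{z\in\partial V}Y[\xi](z);$$

*(b) for every cell $z_0$ and every $j\ge L^{C_0}$,*
$$\mathbb P\Big(\exists\text{ connected }\Gamma\ni z_0:\ |\Gamma|=j,\ \sum_{z\in\Gamma}Y[\xi](z)>j/L\Big)\le e^{-j^{\epsilon_0}}.$$

The second says that local defects can usually be repaired by a small change of the disorder.

**Lemma 5.2.** *Let $\mathcal E_1,\dots,\mathcal E_m$ be events, each depending on the disorder in at most $v$ cells, with $\sum_i\mathbb P(\mathcal E_i)\le1/2$. Let $\mathcal E_*$ be any event and $\nu$ a positive integer. Outside a set of probability at most $2^{-\nu}+2\mathbb P(\mathcal E_*)$, one can change $\omega$ in at most $\nu v$ cells so that none of $\mathcal E_*,\mathcal E_1,\dots,\mathcal E_m$ occurs.*

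## 6. Decay of correlations

**The scales:** Set
$$p=2dC_0+4,\qquad M=\max(M_0,pd+2),\qquad\epsilon=\epsilon_0/2p,$$
$$L_0=\lceil\gamma^{-1/(8(M+d+1))}\rceil,\qquad L_{k+1}=L_k^p,\qquad\delta_k=e^{-L_k^\epsilon}.$$
Let $\rho_0=0$ and $\rho_k=L_k^{1/2}$ for $k\ge1$. Since $N$ is bounded by a power of $L_0$, any fixed power of $NL_{k+2}$ is negligible against $\delta_k^{-1/2}$, uniformly in $k$, as $\gamma\to0$.

For a given $q$, let $B_k(z)$ be the event on spins that $Q(z,L_k/2)$ contains a nonempty connected set of tiles, none of them $q$-good, of diameter at least $\rho_k$. We define two events on the disorder.

**$\mathcal S_k(z)$:** every connected $\Gamma\subset Q(z,3L_{k+1})$ with $|\Gamma|\ge\rho_k$ is stable.

**$\mathcal M_k(z)$:** for every $q$, every admissible $A$, and every pair $\mu,\mu'$ of $q$-states in $Q(z,L_k)$ with domain $A$ and ordered boundary spins, the larger ones for $\mu'$,
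$$\mu'(\sigma_x)-\mu(\sigma_x)\le\delta_k+L_k^{C_2}\,(\mu+\mu')(B_k(z))\qquad\text{for }x\in z\cap A.\tag{6.1}$$

Here $C_2$ is a large constant. The event $\mathcal M_k(z)$ depends only on the disorder in $Q(z,L_k)$. By monotone coupling, (6.1) extends to any two stochastically ordered measures which are mixtures of such $q$-states.

**Lemma 6.1.** *If all cells of $Q(z,3L_1)$ are regular, then $\mathcal S_0(z)$ and $\mathcal M_0(z)$ hold.*

**Proof.** By (3.3), $D(\Gamma,\mathbb Z^d)\le C\gamma^{1/8}NL_1^d=o(N)$ for $\Gamma\subset Q(z,3L_1)$. This gives $\mathcal S_0(z)$.

Let $\Delta_x=\mu'(s_x)-\mu(s_x)\ge0$ and $\Pi=(\mu+\mu')(B_0(z))$. Given the other spins, $\sigma_x$ has mean $\kappa_x'(\beta h_x)$, where $h_x=(J_\gamma*s)_x-J_\gamma(0)\sigma_x$. Couple $\mu$ and $\mu'$ monotonically. For $x$ in $Q(z,L_0/3)$, both values of $h_x$ are within $2\zeta$ of $m_q$ except with probability $\Pi$. Therefore
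$$\Delta_x\le a_x(J_\gamma*\Delta)_x+2\Pi,\qquad a_x=\beta\kappa_x''(\beta m_q)+C\zeta .$$
By (H1), $\beta\kappa''(\beta m_q)<1$. For small $\zeta$, regularity gives $J_\gamma*a\le\bar a<1$ in this box. Convolving with $J_\gamma$ and iterating, we get $J_\gamma*\Delta\le2\bar a^{L_0/4}+C\Pi$ on $z$. This proves (6.1). ∎

**Lemma 6.2.** *If $\mathcal S_k(z)$ and $\mathcal M_k(z)$ each fail with probability at most $\delta_k$ for every $z$, then $\mathcal M_{k+1}(z)$ fails with probability at most $\delta_{k+1}$.*

**Proof.** Call $z'$ *clean* if $\mathcal M_k(z')$ holds and every connected $\Gamma\subset Q(z',3\rho_{k+1})$ with $|\Gamma|\ge\rho_k$ is stable. This has probability at least $1-2\delta_k$ and depends only on the disorder in that box.

The probability that $Q(z,L_{k+1})$ contains $L_k$ unclean cells at mutual distances greater than $6\rho_{k+1}$ is at most
$$\big(2\delta_k(3L_{k+1})^d\big)^{L_k}\le\delta_{k+1}.$$
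Outside this event, the unclean cells occupy at most $13L_k\rho_{k+1}$ spheres around $z$. So we can choose radii $L_{k+1}/4>R_1>\dots>R_{L_k}\ge1$, with gaps larger than $L_k+1$, such that each sphere $\Sigma_i=Q(z,R_i+1)\setminus Q(z,R_i)$ is clean.

Let $\mu,\mu'$ be as in the definition of $\mathcal M_{k+1}(z)$, and let $z'\in\Sigma_i$. If $B_k(z')$ occurs and $B_{k+1}(z)$ does not, the droplet responsible has diameter less than $\rho_{k+1}$. It therefore contains a contour of type $q$ with $\Gamma^+\subset Q(z',3\rho_{k+1})$ and $|\Gamma^+|\ge\rho_k$. By (4.2),
$$(\mu+\mu')(B_k(z'))\le\Pi:=(\mu+\mu')(B_{k+1}(z))+L_{k+1}^de^{-cN(\rho_k\vee1)}.$$

Couple $\mu$ and $\mu'$ monotonically from the outside in. Once the spins outside $Q(z,R_i)$ are sampled, use the identical coupling inside if they agree on $\Sigma_i$. Let $P_i$ be the probability of a disagreement on $\Sigma_i$, and let $n_*=N(3L_{k+1})^d$. Apply (6.1) to the conditional measures in $Q(z,R_i)$, and sum over the sites of $\Sigma_{i+1}$. This gives
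$$P_{i+1}\le n_*\big(\delta_kP_i+L_k^{C_2}\Pi\big).$$
Since $n_*\delta_k\le1/2$, for $x\in z\cap A$ we obtain
$$\mu'(\sigma_x)-\mu(\sigma_x)\le2P_{L_k}\le2^{2-L_k}+4n_*L_k^{C_2}\Pi .$$
For large $C_2$ we have $4n_*L_k^{C_2}\le L_{k+1}^{C_2}$. The terms not involving $B_{k+1}(z)$ sum to at most $\delta_{k+1}$, because $p\epsilon<1/4$. ∎

**The increments:** Order the cells lexicographically. For a solid set $V\ni z$, define
$$I^q(z,V)=F^q(V\cap\{z'\le z\})-F^q(V\cap\{z'<z\}),\qquad I_k^q(z,V)=I^q(z,V\cap Q(z,2L_k)).$$
Then $F^q(V)=\sum_{z\in V}I^q(z,V)$ and $|I^q|\le CN$.

**Lemma 6.3.** *Let $V$ be solid, of diameter at most $6L_{k+2}$, and suppose that $\mathcal M_k(z)$ holds for all $z\in V$. Suppose also that every connected $\Gamma$ with $|\Gamma|\ge\rho_k$, all of whose cells are within distance $3K$ of $V$, is stable within every proper subset of $V$. Then*
$$|I^q(z,V)-I_k^q(z,V)|\le\delta_k^{1/2}\qquad\text{for all }z\in V\text{ and all }q.$$

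**Proof.** Let $A\subsetneq V$ be admissible and $\mu=\mu_A^q$. All droplets are finite, so the argument giving (4.2) yields $\mu(B_k(z'))\le L_{k+2}^C\delta_k$ for every $z'$.

Take $x,y\in A$ with $x\in z'$ and $y\notin Q(z',L_k)$. Apply (6.1) to the measures $\mu(\cdot\mid\sigma_y=\pm1)$, which are ordered by FKG, and multiply by $2\mu(\sigma_y=1)\mu(\sigma_y=-1)$. We get
$$0\le\operatorname{Cov}_\mu(\sigma_x,\sigma_y)\le\delta_k+2L_k^{C_2}\mu(B_k(z'))\le L_{k+2}^C\delta_k .\tag{6.2}$$

For $x\notin A$, formula (3.1) gives $F^q(A\cup x)-F^q(A)=\log\mu(f_x)$. Here $c\le f_x\le C$, and flipping the spin at $x'$ changes $f_x$ by at most $CJ_\gamma(x-x')$. If $x,y\notin A$ do not interact, then
$$F^q(A\cup x\cup y)-F^q(A\cup x)-F^q(A\cup y)+F^q(A)=\log\frac{\mu(f_xf_y)}{\mu(f_x)\mu(f_y)}.\tag{6.3}$$
The functions $C\sum_{x'}J_\gamma(x-x')\sigma_{x'}\pm f_x$ are increasing. So FKG gives, as in [N],
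$$|\operatorname{Cov}_\mu(f_x,f_y)|\le C\sum_{x',y'\in A}J_\gamma(x-x')J_\gamma(y-y')\operatorname{Cov}_\mu(\sigma_{x'},\sigma_{y'}).$$
If $x\in z$ and $y\notin Q(z,2L_k)$, then (6.2) bounds (6.3) by $L_{k+2}^C\delta_k$ in absolute value.

Finally, $I^q-I_k^q$ is a sum of at most $N^2|V|$ terms of the form (6.3). To see this, add the sites of $z$ one at a time, and likewise the sites of $V\cap\{z'<z\}$ outside $Q(z,2L_k)$. Proceed block by block and cell by cell, in order of increasing distance from $z$.

Every intermediate set $A$ is admissible. It cuts at most two blocks. Moreover, each cell not contained in it is equal or adjacent to a cell of one of three infinite connected sets disjoint from $A$: the complement of $V$, the cells after $z$, or the exterior of the current box around $z$. ∎

## 7. The induction on scales

Put $I^q_{-1}=\psi^q_{-1}=-\varphi_*N$. For $k\ge0$ define
$$\psi_k^q(z)=I^q(z,Q(z,2L_k)),\qquad f_k^q(\lambda)=N^{-1}\mathbb E\psi_k^q(z),$$
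$$O_k(z)=N^{-1}\max_q\ \max_{V\ni z\text{ solid}}|I_k^q(z,V)-I_{k-1}^q(z,V)|.$$
The field $O_k$ is stationary and bounded by $C$, and $O_k(z)$ depends only on the disorder in $Q(z,2L_k)$. Also $|\psi_k^q-\psi_{k-1}^q|\le NO_k$. Each $f_k^q$ is continuous in $\lambda$.

**The choice of the parameter:** Let $[a]_\delta$ be the projection of $a$ on $[-\delta,\delta]$, and set
$$\tilde f^q=f_0^q+\sum_{k\ge1}[f_k^q-f_{k-1}^q]_{L_k^{-M}} .$$

**Lemma 7.1.** *There is $\lambda_\gamma$, with $|\lambda_\gamma|\le\gamma^{1/8}$, at which $\tilde f^1=\dots=\tilde f^r$.*

**Proof.** Let $V\subset Q(z,2L_0)$ be solid, and suppose that the cells of $Q(z,3L_1)$ are regular. By Lemma 6.1 and (4.2), all tiles are $q$-good with $\mu_V^q$-probability at least $1/2$. On this event, (3.4) shows that the contribution of $x\in V$ to $\Phi_V(u)$ is at least
$$\varphi_\lambda(m_q)+c(u_x-m_q)^2-C|\lambda||u_x-m_q|\ge\varphi_\lambda(m_q)-C\gamma^{1/4}.$$
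The two parts of Lemma 3.1 now give $F^q(V)=-N|V|(\varphi_\lambda(m_q)+O(\gamma^{1/4}))$. Hence, uniformly in $\lambda$,
$$\tilde f^q=-\varphi_\lambda(m_q)+O(\gamma^{1/4}L_0^d+L_1^{-M})=-\varphi_\lambda(m_q)+o(\gamma^{1/8}).$$

By (H2), the continuous map $G=(\tilde f^{q_i}-\tilde f^{q_0})_{1\le i\le n}$ equals $T\lambda+o(\gamma^{1/8})$ for an invertible matrix $T$. Brouwer's theorem, applied to $\lambda-T^{-1}G(\lambda)$ on the ball of radius $\gamma^{1/8}$, gives a zero of $G$. In the symmetric case, opposite minimizers have the same $\tilde f^q$, by reversing spins and fields. ∎

From now on $\lambda=\lambda_\gamma$.

**Proposition 7.2.** *For every $k\ge0$ and every $z$,*
$$\mathbb P(\mathcal S_k(z)^c)\le\delta_k,\qquad\mathbb P(\mathcal M_k(z)^c)\le\delta_k,\qquad\mathbb EO_k(z)\le L_k^{-M}.$$

**Proof.** For $k=0$ the first two bounds follow from Lemma 6.1. The third follows from (3.3), since $\gamma^{1/8}L_0^d\le CL_0^{-M-1}$.

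Assume the bounds up to level $k$. Lemma 6.2 gives the bound for $\mathcal M_{k+1}$.

Next, suppose that $\mathcal S_k(z)$ holds, as well as $\mathcal M_k(z')$ for all $z'\in Q(z,2L_{k+1})$. Lemma 6.3, applied to $V\cap Q(z,2L_{k+1})$, gives $O_{k+1}(z)\le\delta_k^{1/2}$. Therefore
$$\mathbb EO_{k+1}\le\delta_k^{1/2}+CL_{k+1}^d\delta_k\le L_{k+1}^{-M}.$$
It remains to treat $\mathcal S_{k+1}(z)$.

*Step 1: the local approximation.* By the induction hypothesis, no projection in $\tilde f^q$ is active up to level $k$. Lemma 7.1 thus gives
$$|f_k^q-f_k^{q'}|\le4L_{k+1}^{-M}.\tag{7.1}$$

Apply Lemma 5.1 with $L=L_j$ to $O_j$ and to $\xi_j^q=(\psi_j^q-\psi_{j-1}^q)/N$, for $0\le j\le k$. Apply it also with $L=L_0$ to the indicator $\xi^{\rm irr}$ of irregular cells. Set
$$Y=Y[\xi^{\rm irr}]+\sum_{j\le k}\Big(2Y[O_j]+\sum_qY[\xi_j^q]\Big).$$
Part (a) with $V$ a single cell shows that $\xi^{\rm irr}\le Y$.

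For solid $V$, the difference $I_j^q(z',V)-I_{j-1}^q(z',V)$ equals $N\xi_j^q(z')$ if $Q(z',2L_j)\subset V$. Otherwise it differs from $N\xi_j^q(z')$ by at most $2NO_j(z')$. Summing over $j$ and $z'$,
$$\Big|\sum_{z'\in V}I_k^q(z',V)-N|V|f_k^q\Big|\le N\sum_{\partial V}Y.\tag{7.2}$$

*Step 2: the defects.* Let $Q=Q(z,3L_{k+2})$, $Q^+=Q(z,4L_{k+2})$ and $n_k=L_k^{C_0}$. For $z'\in Q^+$, let $\mathcal E_{z'}$ be the event that $\mathcal M_k(z')$ fails, or that $z'$ belongs to an unstable connected set $\Gamma$ with $\rho_k\le|\Gamma|\le n_k$. This event has probability at most $2\delta_k$ and depends on at most $(3n_k)^d$ cells.

Let $\mathcal E_*$ be the event that some connected $\Gamma\subset Q^+$ with $|\Gamma|\ge n_k$ has $\sum_\Gamma Y>C_3|\Gamma|/L_0$. For a suitable constant $C_3$, Lemma 5.1(b) gives
$$\mathbb P(\mathcal E_*)\le C(k+1)|Q^+|\sum_{j\ge n_k}e^{-j^{\epsilon_0}}\le\delta_{k+1}/4 .$$

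*Step 3: a disorder without defects.* Suppose that none of these events occurs. We claim that, for every solid $V\subset Q$ and all $q,q'$,
$$|F^q(V)-F^{q'}(V)|\le N\sum_{\partial V}(2Y+L_0^{-1}).\tag{7.3}$$

We argue by induction on $|V|$, the empty set being trivial. Let $A\subsetneq V$, and let $\Gamma\subset Q^+$ be connected with $|\Gamma|\ge\rho_k$. If $|\Gamma|\le n_k$, then $\Gamma$ is stable by assumption. If $|\Gamma|\ge n_k$, apply (7.3) to the smaller sets $V_i\subset A$, whose boundaries are disjoint subsets of $\Gamma$. This gives
$$D(\Gamma,A)\le N\sum_\Gamma(3Y+L_0^{-1})\le CN|\Gamma|/L_0\le\tfrac\tau2N|\Gamma|.\tag{7.4}$$
So Lemma 6.3 applies to $V$. Together with (7.1) and (7.2), it yields
$$|F^q(V)-F^{q'}(V)|\le2N\sum_{\partial V}Y+2|V|\delta_k^{1/2}+4N|V|L_{k+1}^{-M}.$$
Since $|V|\le CL_{k+1}^{pd}$ and $M\ge pd+2$, the last two terms sum to at most $N/L_0$. This proves (7.3).

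Consequently (7.4) holds with $A=\mathbb Z^d$ for every connected $\Gamma\subset Q$ with $|\Gamma|\ge n_k$.

*Step 4: repair.* Apply Lemma 5.2 with $\nu=L_k$. With probability at least $1-\delta_{k+1}$, the disorder differs in at most $L_k(3n_k)^d$ cells from one covered by Step 3. The sets $V_i$ are disjoint, so this changes $D(\Gamma,\mathbb Z^d)$ by at most
$$CNL_k^{dC_0+1}=CN\rho_{k+1}/L_k .$$
For $|\Gamma|\ge\rho_{k+1}$ this is less than $\tau N|\Gamma|/2$. Hence $\mathcal S_{k+1}(z)$ holds. ∎

## 8. Proofs of the main results

**Proof of Theorem 2.1.** Fix a cell $z$. By Proposition 7.2, all the events $\mathcal S_k(z)$ hold with probability at least $1-\sum_k\delta_k=1-o(1)$. On this event, every connected set of $j$ cells contained in $Q(z,j)$ is stable: choose $k$ with $\rho_k\le j<\rho_{k+1}$.

Consider $\mu_Q^q$ for any box $Q$. If the tile containing $z$ is not $q$-good, it lies in the bounding box of a contour of type $q$. By Proposition 4.1, this has probability at most $\sum_{j\ge1}j^dC^je^{-cNj}=o(1)$. Thus, uniformly in $Q$ and $x$,
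$$\mathbb E\,\mu_Q^q\big(|(J_\gamma*s)_x-m_q|>\zeta\big)=o(1).\tag{8.1}$$

Average the joint law of $(\omega,s)$ over translations by the sites of $Q$, and take a subsequential limit as $Q\uparrow\mathbb Z^d$. The limit is translation invariant, has first marginal $\mathbb P$, and satisfies (8.1). The DLR equations pass to the limit, because they are local and the law of $\omega$ is fixed. Conditioning on $\omega$ gives a covariant state $\mu^q$.

All of this holds for every small $\zeta$. Letting $\zeta$ decrease slowly with $\gamma$ gives (2.2). By the ergodic theorem, the spatial average of $\mu_\omega^q(\sigma_x)$ is almost surely $\mathbb E\mu_\omega^q(\sigma_0)=m_q+o(1)$. So the measures are distinct. ∎

**Proof of Corollary 2.2.** With $\lambda=h-h_0$, the derivative in (H2) is $-\beta(m_2-m_1)\ne0$. In the symmetric case take $n=0$.

For Gaussian fields, $m\mapsto\mathbb E\tanh\beta(m+\theta\omega_0)$ is odd and strictly concave on $(0,\infty)$. Indeed, its second derivative is a Gaussian convolution of an odd function that is negative on $(0,\infty)$. If its slope at $0$ exceeds one, it has exactly one positive fixed point, where the slope is less than one. This is (H1) with $r=2$. ∎

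**Proof of Corollary 2.3.** Appendix B verifies (H1) and (H2) for $\lambda=\theta-\theta_c$, with minimizers $0,\pm m^*$. Theorem 2.1 gives the three states.

The pressure is convex in $\theta$. By Jensen's inequality in large boxes, each covariant state provides the subgradient $\beta\,\mathbb E[\omega_0\mu_\omega(\sigma_0)]$. By the DLR equation and (2.2), for $\mu^q$ this tends to $\beta\,\mathbb E[\omega_0\tanh\beta(m_q+\theta_c\omega_0)]$. The limits for $0$ and $m^*$ differ by $\partial_\theta(\varphi(m^*)-\varphi(0))\ne0$. So there are two distinct subgradients for small $\gamma$. ∎

## 9. Appendix A

**Proof of Lemma 5.1.** Take
$$M_1=4d(2d+1),\quad M_0=9d(M_1+d+2),\quad C_0=20d(2d+1),\quad\epsilon_0=\frac1{5(2d+1)}.$$
Choose $S=2^{i_0}\in[L^{9d},2L^{9d})$. Let $R_i(z)$ be the dyadic cube of side $2^i$ containing $z$, and let $\xi_R$ be the average of $\xi-\mathbb E\xi$ over $R$. Let $a_i(z)$ be the maximum of $|\xi_R|$ over the $2^d$ children $R$ of $R_{i+1}(z)$. Define
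$$Y[\xi](z)=3\sum_{z'\in Q(z,S)}|\xi(z')|+C\sum_{i\ge i_0}2^ia_i(z).$$

(a) We may assume that $Y[\xi]$ is finite on $\partial V$. Then $\xi_{R_i(z)}\to0$ for $z\in V$, since $R_i(z)$ meets $\partial V$ for large $i$. Hence
$$\xi(z)-\mathbb E\xi=\big(\xi(z)-\mathbb E\xi-\xi_{R_{i_0}(z)}\big)+\sum_{i\ge i_0}\big(\xi_{R_i(z)}-\xi_{R_{i+1}(z)}\big).$$
Sum this over $V$. The first term has zero sum on each dyadic cube of side $S$, so only cubes meeting $\partial V$ contribute. Each contributes at most twice its sum of $|\xi|$. Together with the second sum in (a), this is covered by the first part of $Y[\xi]$.

The $i$-th term has zero sum on each dyadic cube $R$ of side $2^{i+1}$, and is bounded there by $2a_i$. Its sum over $V\cap R$ is therefore at most
$$2a_i\min(|V\cap R|,|R\setminus V|)\le C2^ia_i|\partial V\cap R|,$$
by the discrete $L^1$ Poincaré inequality in a cube. This proves (a).

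(b) Call $z$ *$i$-bad* if $a_i(z)>2^{-9i/8}$, or if $i=i_0$ and $\sum_{Q(z,S)}|\xi|>S^{-1/8}$. This depends only on the disorder within distance $3\cdot2^i$ of $z$, and
$$Y[\xi](z)\le CS^{-1/8}+C\sum_{i\ge i_0}2^{di}\mathbf 1\{z\text{ is }i\text{-bad}\}.$$
McDiarmid's inequality and $d\ge3$ give
$$\mathbb P(a_i>2^{-9i/8})\le C\exp\{-c\,2^{i(d-9/4)}L^{-2d}\}\le\exp\{-2^{i/2}\}.$$
Using also Markov's inequality at $i=i_0$, a cell is $i$-bad with probability at most $\pi_i$, where $\pi_{i_0}=S^{-M_1}$ and $\pi_i=\exp\{-2^{i/2}\}\le2^{-M_1i}$ for $i>i_0$.

If $\Gamma$ contains at most $j2^{-(d+1)i}$ cells that are $i$-bad, for every $i$, then $\sum_\Gamma Y[\xi]\le CjS^{-1/8}\le j/L$. Otherwise, for some $i$, it contains $t_i=\lceil cj2^{-(2d+1)i}\rceil$ such cells at mutual distances greater than $6\cdot2^i$. The corresponding events are independent.

We count their positions as for greedy lattice animals [CGGK]. By walking around a spanning tree from $z_0$, any $t$ cells of $\Gamma$ can be ordered so that the successive distances sum to at most $2j$. The number of such sequences is at most
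$$e^{2t}\Big(\sum_ze^{-t|z|/j}\Big)^t\le(C(j/t)^d)^t .$$
So failure at level $i$ has probability at most $(C2^{d(2d+1)i}\pi_i)^{t_i}\le\pi_i^{t_i/2}$.

If $2^{(2d+1)i}\le\sqrt j$, this is at most $2^{-ci\sqrt j}$. That range includes $i_0$, because $j\ge L^{C_0}$. For the other $i$ it is at most $\exp\{-2^{i/2}/2\}$, with $2^{i/2}>j^{1/(4(2d+1))}$. Summing over $i$ proves (b). ∎

**Proof of Lemma 5.2.** We use the procedure of [MT]. Give each cell an infinite list of independent copies of its disorder, starting with the actual one. As long as some $\mathcal E_i$ occurs, take the first such event and move to the next copy in all the cells on which it depends.

Fix a sequence $i_1,\dots,i_t$. If the procedure begins with it, these $t$ events occur on prescribed and disjoint entries of the lists. This has probability at most $\prod_{l\le t}\mathbb P(\mathcal E_{i_l})$. The configuration reached afterwards uses none of those entries, so requiring it to lie in $\mathcal E_*$ multiplies the bound by $\mathbb P(\mathcal E_*)$.

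Summing over sequences, the procedure makes $\nu$ or more steps with probability at most $2^{-\nu}$. It stops in $\mathcal E_*$ with probability at most $\sum_{t\ge0}2^{-t}\mathbb P(\mathcal E_*)=2\mathbb P(\mathcal E_*)$. ∎

## 10. Appendix B

We verify (H1) and (H2) for the bimodal field with $\beta>3/2$. The mean field phase diagram is known [A], [SW], but we also need its non-degeneracy. With $y=2\beta m$ and $a=\cosh2\beta\theta$,
$$\varphi(m)=\frac\beta2m^2-\frac12\log\frac{\cosh y+a}{1+a}.$$
Thus $\varphi(0)=0$, and $\partial_a\varphi(m)>0$ for $m\ne0$. For $m>0$, the derivative $\varphi'(m)$ is a positive smooth multiple of $-W(y)$, where
$$W(y)=(2\beta-1-a)+\sum_{k\ge1}\Big(\frac{2\beta}{2k+1}-1\Big)\frac{y^{2k}}{(2k)!}.$$

At $a=2\beta-1$, the coefficient of $y^2$ is positive, so $\min\varphi<0$. For large $a$, the point $0$ is the only minimizer. Hence
$$a_c=\sup\{a:\min\varphi<0\}\in(2\beta-1,\infty),$$
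and we define $\theta_c>0$ by $\cosh2\beta\theta_c=a_c$.

At $a_c$ we have $W(0)<0$, so $\varphi''(0)>0$. The minimizers for $a<a_c$ therefore stay away from $0$ as $a\uparrow a_c$. In the limit there is $m^*>0$ with $\varphi(m^*)=0=\min\varphi$.

Now $\varphi'$ vanishes at $m^*$ and somewhere in $(0,m^*)$. The coefficients of $W$ change sign twice. By Descartes' rule of signs for power series, $W$ has at most two positive zeros counted with multiplicity. So both zeros are simple, and the minimizers are exactly $0$ and $\pm m^*$, all non-degenerate. This is (H1). Finally $\partial_\theta(\varphi(m^*)-\varphi(0))>0$, which is (H2).

## References

[A] Aharony, A. Tricritical points in systems with random fields. *Phys. Rev. B* **18** (1978), 3318–3327.

[AW] Aizenman, M., Wehr, J. Rounding effects of quenched randomness on first-order phase transitions. *Commun. Math. Phys.* **130** (1990), 489–528.

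[BK] Bricmont, J., Kupiainen, A. Phase transition in the 3d random field Ising model. *Commun. Math. Phys.* **116** (1988).

[BKu] Bovier, A., Külske, C. Coarse-graining techniques for (random) Kac models. In *Interacting Stochastic Systems*, Springer, 2005.

[BMOST] Benois, O., Mourragui, M., Orlandi, E., Saada, E., Triolo, L. Quenched large deviations for Glauber evolution with Kac interaction and random field. arXiv preprint, 2011.

[BZ] Bovier, A., Zahradník, M. The low-temperature phase of Kac–Ising models. *J. Stat. Phys.* **87** (1997).

[CGGK] Cox, J. T., Gandolfi, A., Griffin, P. S., Kesten, H. Greedy lattice animals I: upper bounds. *Ann. Appl. Probab.* **3** (1993).

[COP] Cassandro, M., Orlandi, E., Picco, P. Typical configurations for one-dimensional random field Kac model. *Ann. Probab.* **27** (1999), 1414–1467.

[CP] Cassandro, M., Presutti, E. Phase transitions in Ising systems with long but finite range interactions. *Markov Process. Related Fields* **2** (1996).

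[CZLZ] Chen, Y., Zhou, J., Liu, R., Zhou, H.-J. The stability of long-range order in disordered systems: a generalized Ding–Zhuang argument. arXiv:2507.11445.

[DLX] Ding, J., Liu, Y., Xia, A. Long range order for three-dimensional random field Ising model throughout the entire low temperature regime. arXiv:2209.13998.

[DZ] Ding, J., Zhuang, Z. Long range order for random field Ising and Potts models. arXiv:2110.04531.

[FFS] Fisher, D. S., Fröhlich, J., Spencer, T. The Ising model in a random magnetic field. *J. Stat. Phys.* **34** (1984).

[FME] Fytas, N. G., Malakis, A., Eftaxias, K. First-order transition features of the 3D bimodal random-field Ising model. arXiv:0802.0073.

[I] Imbrie, J. Z. The ground state of the three-dimensional random-field Ising model. *Commun. Math. Phys.* **98** (1985).

[Ku] Külske, C. On the Gibbsian nature of the random field Kac model under block-averaging. *J. Stat. Phys.* **104** (2001).

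[LMP] Lebowitz, J. L., Mazel, A., Presutti, E. Liquid–vapor phase transitions for systems with finite-range interactions. *J. Stat. Phys.* **94** (1999).

[LP] Lebowitz, J. L., Penrose, O. Rigorous treatment of the van der Waals–Maxwell theory of the liquid–vapor transition. *J. Math. Phys.* **7** (1966), 98–113.

[MO] Martinelli, F., Olivieri, E. Approach to equilibrium of Glauber dynamics in the one phase region I. *Commun. Math. Phys.* **161** (1994).

[MT] Moser, R. A., Tardos, G. A constructive proof of the general Lovász local lemma. *J. ACM* **57** (2010).

[N] Newman, C. M. Normal fluctuations and the FKG inequalities. *Commun. Math. Phys.* **74** (1980).

[SW] Salinas, S. R., Wreszinski, W. F. On the mean-field Ising model in a random external field. *J. Stat. Phys.* **41** (1985).

[T] Timár, Á. Boundary-connectivity via graph theory. *Proc. Amer. Math. Soc.* **141** (2013).

[Z] Zahradník, M. An alternate version of Pirogov–Sinai theory. *Commun. Math. Phys.* **93** (1984).
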